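\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{\indent Theorem}[section]
\newtheorem{defn}[theorem]{\indent Definition}
\newtheorem{lemma}[theorem]{\indent Lemma}
\newtheorem{remark}{\indent Remark}[section]
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title{Cohen--Lenstra--Martinet moments at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent Abstract. Let $K$ be a global function field of
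characteristic $p$ which contains $\F_Q$, where $Q\ge 3$. For the
cyclic extensions of $K$ of degree $Q-1$, ordered by height, we
compute the first $Q-2$ moments of a faithful eigenspace of the
$p$-torsion of the class group. They agree with the
Cohen--Lenstra--Martinet heuristics. The field $K$ is fixed, and its
constant field need not be large. It follows that each rank occurs
with the predicted probability, up to an error of at most
$\frac32\prod_{i=1}^{Q-2}(Q^i-1)^{-1}$.

\medskip
\noindent 2020 Mathematics Subject Classification: 11R29, 11R45,
11R58, 11G20.

\section{Introduction}

Let $K$ be a global field, $\Gamma$ a finite group and $p$ a prime
not dividing $|\Gamma|$. The heuristics of Cohen, Lenstra and Martinet
\cite{CL,CM} predict the distribution of the $p$-parts of the class
groups of the $\Gamma$-extensions of $K$. The prediction may be
expressed through moments, i.e.\ average numbers of surjections onto a
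fixed module \cite{WW}. Friedman and Washington \cite{FW} carried the
heuristics over to function fields. Cais, Ellenberg and Zureick-Brown
\cite{CEZ} gave a model which leads to the same law when $p$ is the
characteristic.

Few of these moments are known. The classical example is the
following.

\begin{theorem}\label{t1.1}
{\rm (Davenport and Heilbronn \cite{DH})} Order the imaginary
quadratic number fields by discriminant. The average number of
surjections from the class group onto $\mathbb{Z}/3\mathbb{Z}$ is $1$.
\end{theorem}

For other global fields see \cite{DW,BSW}. Over $\F_q(x)$ much more has
been obtained from the topology of Hurwitz spaces. The results of
\cite{EVW,LWZ} approach the predicted values as $q\to\infty$, and
Landesman and Levy \cite{LL} compute each moment exactly when $q$ is
large in terms of that moment. These three papers require $p$ to be
different from the characteristic.

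Here we treat the case where $p$ is the characteristic, and we obtain
many moments over one prescribed field. Let $K$ be the function field
of a smooth projective geometrically connected curve $X$ over
$k=\F_q$. Let $Q\ge3$ be a power of $p=\operatorname{char}k$ with
$\F_Q\subset k$. A line bundle $\cL$ on $X$ and a nonzero section $f$
of $\cL^{Q-1}$ define a Kummer cover
\[
C_f:\quad y^{Q-1}=f ,
\]
by which we mean the smooth projective model. An element
$\zeta\in\F_Q^\times$ acts by $\sigma_\zeta(y)=\zeta y$. When $C_f$ is
geometrically connected, put
\[
A_f=\{a\in\Pic^0(C_f)[p]\otimes_{\F_p}\F_Q:\
\sigma_\zeta a=\zeta^{-1}a \mbox{ for all }\zeta\in\F_Q^\times\}.
\]
We let $f$ run through a family $\cF(\cL,\Sigma)$ cut out by an
admissible system $\Sigma$ of local conditions (see Definition
\ref{d2.1}). The sections with only simple zeros form one such family.
Another choice of $\Sigma$ gives, as $\cL$ varies, all geometric
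cyclic extensions of degree $Q-1$, ordered by the height $\deg\cL$.

For the divisor class group $\Pic^0$ the heuristics predict the law of
unit rank zero. Thus $\dim_{\F_Q}A_f$ should be equal to $j$ with
probability
\[
\pi_j=\frac{1}{|GL_j(\F_Q)|}\prod_{i>j}(1-Q^{-i}),
\]
and every moment should be equal to $1$. We prove two theorems.

\begin{theorem}\label{t1.2}
Let $\Sigma$ be admissible and let $1\le r\le Q-2$. As
$\deg\cL\to\infty$, the average over $f\in\cF(\cL,\Sigma)$ of the
number of $\F_Q$-linear surjections $A_f\to\F_Q^r$ tends to $1$.
\end{theorem}

\begin{theorem}\label{t1.3}
Let $\Sigma$ be admissible, and let $\pi_j(\cL)$ be the proportion of
$f\in\cF(\cL,\Sigma)$ with $\dim_{\F_Q}A_f=j$.

{\rm (1)} For every $j\ge0$,
\[
\limsup_{\deg\cL\to\infty}|\pi_j(\cL)-\pi_j|\ \le\
\frac32\prod_{i=1}^{Q-2}\frac{1}{Q^i-1}.
\]

{\rm (2)} If $0\le j\le Q-3$, then
$\liminf_{\deg\cL\to\infty}\pi_j(\cL)>0$.
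\end{theorem}

With $Q=p$ these theorems apply to every global function field of odd
characteristic. For example, they apply to the curves $y^{p-1}=f(x)$
over the prime field $\F_p$, where $f$ is a squarefree polynomial whose
degree tends to infinity. For $p=7$, the proportion of these curves
with $A_f=0$ is eventually within $10^{-12}$ of
$\prod_{i\ge1}(1-7^{-i})=0.83679\ldots$. With $Q=4$ we obtain the
first two moments of the $2$-torsion of the class groups of cyclic
cubic extensions of any global function field containing $\F_4$.

The case $Q=3$ of Theorem \ref{t1.2} is an analogue of Theorem
\ref{t1.1}, and we claim no novelty for it. To our knowledge the cases
$Q\ge4$ are new. We do not prove the heuristics in full. The moments
with $r\ge Q-1$, the higher $p$-power torsion, and the eigenspaces not
conjugate to $A_f$ under Frobenius are not determined here.

The proof starts from the fact that $A_f$ is the fixed space of a
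Cartier operator which depends additively on $f$. The same fact was
used by Garton, Thunder and Weir \cite{GTW} to study $a$-numbers of
hyperelliptic curves in characteristic three. We fix $r$ differentials
and count the sections $f$ for which all of them are fixed. These
sections form a torsor under the global sections of a vector bundle.
The main point is that this bundle has no first cohomology when
$r\le Q-2$, whatever the differentials are. The concluding sieve
separates places of small, medium and large degree, as in \cite{Po}.

Section 2 defines the families and collects some estimates for sheaves
on $X$. Section 3 describes $A_f$ in terms of differentials. Theorem
\ref{t1.2} is proved in Section 4, and Theorem \ref{t1.3} is deduced
from it in Section 5.

Notation and conventions. The curve $X$ and the number $Q=p^s$ are
fixed. Implied constants depend only on $X$ and $Q$, unless a subscript
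indicates otherwise. We write

\begin{quotation}
$\omega$, $\gamma$ for the canonical bundle and the genus of $X$,

$F:X\to X$ for the absolute $Q$-th power Frobenius,

$\cN=\cL^{Q-1}$ and $\cM=\omega\otimes\cL$,

$e=\deg\cL$ and $d=\deg\cN=(Q-1)e$,

$O_P$, $K_P$, $v_P$ for the completed local ring at a place $P$, its
fraction field and its valuation,

$|P|=q^{\deg P}$, and $\mu$ for Haar measure of total mass $1$.
\end{quotation}

We always assume that $e$ is sufficiently large. At each place we fix a
uniformizer $t=t_P$ and, for each $\cL$, a generator of
$\cL\otimes O_P$. Together with $dt$, this identifies local sections of
$\cN$ and of $\cM$ with elements of $O_P$. All estimates are uniform in
the choice of the generators.

\section{Preliminaries}

\begin{defn}\label{d2.1}\rm
A system $\Sigma=(\Sigma_P)_P$ of nonempty compact open subsets
$\Sigma_P\subset O_P$ is admissible if

(i) $v_P(f)<Q-1$ for every $P$ and every $f\in\Sigma_P$, and

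(ii) $\Sigma_P\supset\{f\in O_P:v_P(f)\le1\}$ for all but finitely many
$P$.

\noindent The family $\cF=\cF(\cL,\Sigma)$ consists of those
$f\in H^0(\cN)$ such that $f\in\Sigma_P$ for all $P$ and $C_f$ is
geometrically connected. Put $\delta=\prod_P\mu(\Sigma_P)$. This number
is positive, since $\mu(\Sigma_P)\ge1-|P|^{-2}$ for almost all $P$.
\end{defn}

\begin{remark}\rm
For $a\in K^\times$ there is a unique divisor $D$ such that all
coefficients of $\operatorname{div}(a)+(Q-1)D$ lie between $0$ and
$Q-2$. Taking $\cL=\cO(D)$, we see that every geometric cyclic
extension of degree $Q-1$ occurs for the system
$\Sigma_P=\{v_P<Q-1\}$. Squarefree polynomials of degree $n$ are
obtained on $X=\mathbb{P}^1$ by taking $e=\lceil n/(Q-1)\rceil$ and
requiring $v_\infty(f)=d-n$. This gives one system for each class of
$n$ modulo $Q-1$.
\end{remark}

\begin{lemma}\label{l2.2}
{\rm (1)} For any $R>0$, the number of nonzero $f\in H^0(\cN)$ with a
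multiple zero at some place of degree $>R$ is $O(q^{d-R})$.

{\rm (2)} Let $\Sigma$ be admissible. Let $S$ be a finite set of places
containing the exceptions to {\rm (ii)}, and put
\[
\cF_S=\{f\in H^0(\cN):f\in\Sigma_P\mbox{ for all }P\in S\}.
\]
If $e$ is large, every $f\in\cF_S\setminus\cF$ has a multiple zero
outside $S$.

{\rm (3)} $|\cF|/|H^0(\cN)|\to\delta$ as $e\to\infty$.
\end{lemma}

\begin{proof}
The bundle $\cN(-2P)$ has at most $q^{d+1}|P|^{-2}$ nonzero sections.
Summing over $P$ gives (1).

Suppose that $f\in\cF_S$ has no multiple zero outside $S$. Then it
satisfies all the local conditions. Its zeros in $S$ have bounded total
degree, so it has a simple zero when $e$ is large. By Eisenstein's
criterion $C_f$ is geometrically connected. This proves (2).

By Riemann--Roch, $|\cF_S|/|H^0(\cN)|=\prod_{P\in S}\mu(\Sigma_P)$ for
large $e$. Take for $S$ the set of places of degree at most $R$, apply
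(1) and (2), and let $R\to\infty$. This proves (3).
\end{proof}

For a nonzero vector bundle $\cE$ on $X$, let $\lambda(\cE)$ be the
least slope of a nonzero locally free quotient of $\cE$.

\begin{lemma}\label{l2.3}
{\rm (1)} If $\lambda(\cE)>2\gamma-2$, then $H^1(\cE)=0$. If
$\lambda(\cE)\ge-c$ and $\cE$ has rank at most $Q$, then
$h^0(\cE)\le\deg\cE+O_c(1)$.

{\rm (2)} The bundle $F_*\cN$ has rank $Q$ and degree $d+O(1)$, and
each of its subsheaves of rank $a$ has degree at most $ad/Q+O(1)$.
There is a line bundle $\cA$ of degree $d/Q+O(1)$ such that
$F_*\cN\otimes\cA^{-1}$ is globally generated.
\end{lemma}

\begin{proof}
(1) If $H^1(\cE)\ne0$, Serre duality gives a nonzero map
$\cE\to\omega$, so $\lambda(\cE)\le2\gamma-2$. For the second assertion,
fix an effective divisor $D$ of degree $>c+2\gamma-2$. Then
$h^0(\cE)\le h^0(\cE(D))=\chi(\cE(D))$.

(2) The group $\Pic(X)/Q\Pic(X)$ is finite. Choose representatives
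$\cN_i$ of its elements. The projection formula gives
$F_*(\cN_i\otimes\cA^Q)=F_*\cN_i\otimes\cA$ for every line bundle
$\cA$. Hence we may choose the $\cN_i$ so that each $F_*\cN_i$ is
globally generated. Write $\cN=\cN_i\otimes\cA^Q$. Then
$F_*\cN\otimes\cA^{-1}$ is one of finitely many fixed globally
generated bundles of rank $Q$. All the assertions follow.
\end{proof}

For a subsheaf $\cB\subset\cO^r$ put $h(\cB)=-\deg\cB$. This is a
nonnegative integer.

\begin{lemma}\label{l2.4}
Let $r\le Q$. The number of coherent subsheaves $\cB\subset\cO^r$ with
$h(\cB)=h$ is $O((h+1)^rq^{rh})$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Put
$\cB'=\cB\cap\cO^{r-1}$ and $h'=h(\cB')$. The subsheaves with
$\cB=\cB'$ are covered by the induction hypothesis.

Otherwise the last projection maps $\cB$ onto $\cO(-D)$, where $D$ is
effective of degree $h-h'$. There are $O(q^{h-h'})$ such divisors. Given
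$\cB'$ and $D$, the sheaf $\cB$ is determined by a map
$\cO(-D)\to\cO^{r-1}/\cB'$, i.e.\ by a section of
$\cG=(\cO^{r-1}/\cB')(D)$. Let $a\le r-1$ be the rank of $\cG$. The
generic fibre of $\cG$ is spanned by global sections, so $\cG$ contains
$\cO^a$ with torsion quotient. Therefore
\[
h^0(\cG)\le a+\deg\cG\le h'+(r-1)(h-h'+1).
\]
The number of $\cB$ with a given $h'$ is thus
\[
O\big((h+1)^{r-1}q^{(r-1)h'}\cdot q^{h-h'}\cdot q^{h'+(r-1)(h-h')}\big)
=O((h+1)^{r-1}q^{rh}).
\]
Now sum over $0\le h'\le h$.
\end{proof}

Put $\eta(H)=\sum_{h>H}(h+1)^Qq^{-h}$. Then $q^{-H}=O(\eta(H))$, and
$\eta(H)\to0$ as $H\to\infty$. Lemma \ref{l2.4} shows that
\begin{equation}\label{eq2.1}
\sum_{\cB\subset\cO^r,\ h(\cB)>H}q^{-(Q-1)h(\cB)}=O(\eta(H))
\qquad\mbox{if } r\le Q-2 .
\end{equation}

\section{Theorems of Cartier and Serre}

We recall the Cartier operator $\mathcal{C}$ on the differentials of a
curve over a perfect field; see \cite[\S\S10--11]{Se}. It is additive,
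it commutes with separable pull-back, and it satisfies
$\mathcal{C}(a^p\xi)=a\,\mathcal{C}(\xi)$. Its $s$-th power defines an
$\cO_X$-linear map
\[
T:F_*(\cN\otimes\cM)=F_*(\omega\otimes\cL^Q)\longrightarrow
\omega\otimes\cL=\cM .
\]
With our local identifications,
\begin{equation}\label{eq3.1}
T\Big(\sum_n c_nt^n\Big)=\sum_m c_{Qm+Q-1}^{1/Q}\,t^m .
\end{equation}
In particular
\begin{equation}\label{eq3.2}
T(t^nO_P)=t^{\lfloor n/Q\rfloor}O_P .
\end{equation}

\begin{theorem}\label{t3.1}
{\rm (Serre \cite[Proposition 10]{Se})} Let $C$ be a smooth projective
connected curve over an algebraically closed field of characteristic
$p$. Send the class of a divisor $D$ with $pD=\operatorname{div}(u)$ to
$du/u$. This is an isomorphism from $\Pic^0(C)[p]$ onto the group of
regular differentials fixed by $\mathcal{C}$.
\end{theorem}

\begin{defn}\label{d3.2}\rm
For any $f\in H^0(\cN)$ put
\[
V_f=\{g\in H^0(\cM):T(fg)=g\}.
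\]
This is a vector space over $\F_Q$, and $V_0=0$.
\end{defn}

\begin{lemma}\label{l3.3}
If $f\in\cF$, then $A_f\simeq V_f$ as vector spaces over $\F_Q$.
\end{lemma}

\begin{proof}
Over $\overline{k}$, the space of regular differentials on $C_f$ is the
direct sum of a subspace on which $\mathcal{C}$ is nilpotent and a
subspace with a basis fixed by $\mathcal{C}$. Hence Theorem \ref{t3.1}
identifies $\Pic^0(C_{f,\overline{k}})[p]\otimes\F_Q$ with the space of
regular differentials fixed by $\mathcal{C}^s$. The identification
respects the automorphisms $\sigma_\zeta$. It also respects the Galois
group of $k$, because $\F_Q\subset k$. Over a finite field every
invariant divisor class contains a rational divisor. Taking invariants,
we find that $A_f$ is the space of regular differentials $\xi$ on $C_f$
with $\mathcal{C}^s\xi=\xi$ and $\sigma_\zeta\xi=\zeta^{-1}\xi$ for all
$\zeta$.

The last condition says that $\xi=g/y$ for a rational section $g$ of
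$\cM$. Consider a point above $P$ with ramification index $m$. The
order of $y$ there is $n=m\,v_P(f)/(Q-1)$, and $0\le n\le m-1$ since
$v_P(f)<Q-1$. The ramification is tame, so $\xi$ has order
$m\,v_P(g)+m-1-n$. This is nonnegative if and only if $v_P(g)\ge0$.
Thus $\xi$ is regular if and only if $g\in H^0(\cM)$. Finally
$\mathcal{C}^s(g/y)=\mathcal{C}^s(fg/y^Q)=T(fg)/y$.
\end{proof}

The next lemma is the reason why the moments are exactly $1$.

\begin{lemma}\label{l3.4}
For $f\in O_P$ define an additive map $\theta_f:O_P\to O_P$ by
$\theta_f(g)=T(fg)-g$.

{\rm (1)} If $v_P(f)<Q-1$, then $\theta_f$ is surjective.

{\rm (2)} For every $f$, the subgroup $\theta_f(O_P)+tO_P$ has index at
most $Q$ in $O_P$.
\end{lemma}

\begin{proof}
Let $\langle g,u\rangle$ be the trace to $\F_p$ of the residue of
$gu\,dt$. This pairing identifies $K_P/O_P$ with the Pontryagin dual of
$O_P$. We have $uT(fg)=T(fgu^Q)$, and (\ref{eq3.1}) shows that $T$
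preserves the trace of the residue. Hence
\[
\langle\theta_f(g),u\rangle=\langle g,fu^Q-u\rangle .
\]
So the annihilator of the compact subgroup $\theta_f(O_P)$ consists of
the classes $u$ with $fu^Q-u\in O_P$.

If $v_P(f)<Q-1$ and $v_P(u)<0$, then $v_P(fu^Q)<v_P(u)$, so $u$ is not
in the annihilator. This proves (1).

For (2) we may assume that $v_P(f)\ge Q-1$. Let $a$ be the residue
class of $f/t^{Q-1}$. The annihilator of $\theta_f(O_P)+tO_P$ consists
of the classes $c/t$, where $c$ lies in the residue field and
$ac^Q=c$. There are at most $Q$ of them.
\end{proof}

\section{Proof of Theorem \ref{t1.2}}

Let $1\le r\le Q-1$. From now on $g=(g_1,\ldots,g_r)$ denotes an
$r$-tuple, and $T$ is applied to each coordinate. A tuple
$g\in H^0(\cM)^r$ defines an $\cO_X$-linear map
\[
\tau_g:F_*\cN\to\cM^{\oplus r},\qquad f\mapsto T(fg).
\]
Thus $g\in V_f^r$ if and only if $\tau_g(f)=g$. Write the image of
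$\tau_g$ as $\cB_g\otimes\cM$ with $\cB_g\subset\cO^r$, and let $\cK_g$
be the kernel. We obtain an exact sequence of vector bundles
\begin{equation}\label{eq4.1}
0\to\cK_g\to F_*\cN\to\cB_g\otimes\cM\to0 .
\end{equation}
Since $F$ is flat, $F^*\cB$ is a subsheaf of $F^*\cO^r=\cO^r$ for every
$\cB\subset\cO^r$. It is generated locally by the vectors $b^{(Q)}$
with $b\in\cB$, where $b^{(Q)}$ is obtained by raising the coordinates
of $b$ to the $Q$-th power.

In the same way, a local tuple $g\in O_P^r$ defines the submodule
$B_P(g)=T(O_P\,g)$ of $O_P^r$. Let $i_P(g)\le\infty$ be its index. For
a global tuple $g$, the module $B_P(g)$ is the completed stalk of
$\cB_g$. In particular $\prod_Pi_P(g)=q^{h(\cB_g)}$ when $\cB_g$ has
rank $r$.

\begin{lemma}\label{l4.1}
Every $g\in O_P^r$ belongs to $F^*B_P(g)$.
\end{lemma}

\begin{proof}
Choose a basis $b_1,\ldots,b_r$ of $O_P^r$ such that
$B_P(g)=\bigoplus t^{a_i}O_Pb_i$, where $0\le a_i\le\infty$ and
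$t^\infty=0$. The vectors $b_i^{(Q)}$ also form a basis. Write
$g=\sum c_ib_i^{(Q)}$. Then $T(fg)=\sum T(fc_i)b_i$, so
$T(c_iO_P)\subset t^{a_i}O_P$. By (\ref{eq3.2}) we get
$v_P(c_i)\ge Qa_i$.
\end{proof}

\begin{lemma}\label{l4.2}
Let $0\ne g\in H^0(\cM)^r$. Let $b$ be the rank of $\cB=\cB_g$, and put
$h=h(\cB)$.

{\rm (1)} $g\in H^0(F^*\cB\otimes\cM)$ and
$h^0(F^*\cB\otimes\cM)\le be-Qh+O(1)$. In particular $h=O(e)$.

{\rm (2)} $\lambda(\cK_g)\ge(Q-1-b)e/Q-O(1)$ and
$h^0(\cK_g)\le d-be+h+O(1)$.
\end{lemma}

\begin{proof}
(1) The first assertion follows from Lemma \ref{l4.1}. Take $\cA$ as in
Lemma \ref{l2.3}(2). By (\ref{eq4.1}) the bundle
$\cB\otimes\cM\otimes\cA^{-1}$ is globally generated. So is its
pull-back by $F$, which is
\[
(F^*\cB\otimes\cM)\otimes(\cM^{Q-1}\otimes\cA^{-Q}).
\]
The second factor has degree $O(1)$. Hence
$\lambda(F^*\cB\otimes\cM)\ge-O(1)$. Since $F^*\cB\otimes\cM$ has degree
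$be-Qh+O(1)$, Lemma \ref{l2.3}(1) gives the bound.

(2) The bundle $\cK_g$ has rank $Q-b\ge1$ and degree $d-be+h+O(1)$.
Consider a locally free quotient of $\cK_g$ of rank $a\ge1$. Its kernel
is a subsheaf of $F_*\cN$ of rank $Q-b-a$. By Lemma \ref{l2.3}(2), and
since $h\ge0$, the quotient has degree at least
\[
(Q-1-b)e-(Q-b-a)\frac{(Q-1)e}{Q}-O(1)=\frac{a(Q-1)-b}{Q}\,e-O(1).
\]
As $a(Q-1)-b\ge a(Q-1-b)$, the bound for $\lambda(\cK_g)$ follows.
Since $b\le Q-1$, Lemma \ref{l2.3}(1) now gives the bound for
$h^0(\cK_g)$.
\end{proof}

We call $(f,g)\in H^0(\cN)\times H^0(\cM)^r$ a solution if
$\tau_g(f)=g$ and $g_1,\ldots,g_r$ are linearly independent over
$\F_Q$. The number of solutions with a given $f$ equals the number of
surjections $V_f\to\F_Q^r$. For an integer $H\ge1$, we call $g$
$H$-regular if $\cB_g$ has rank $r$ and $h(\cB_g)\le H$. A linear
relation over $\F_Q$ among the $g_i$ holds on all of $\cB_g$. So the
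coordinates of an $H$-regular tuple are linearly independent over
$\F_Q$.

\begin{lemma}\label{l4.3}
{\rm (1)} $\sum_{f\in H^0(\cN)}|V_f|^{Q-1}=O(e^Qq^d)$.

{\rm (2)} Let $r\le Q-2$. The number of solutions $(f,g)$ in which $g$
is not $H$-regular is $O(\eta(H)q^d)+O_H(q^{d-e})$.
\end{lemma}

\begin{proof}
For a given $g$, the equation $\tau_g(f)=g$ is satisfied by at most
$|H^0(\cK_g)|$ sections $f$. Let $\cB\ne0$ have rank $b$, and put
$h=h(\cB)$. By Lemma \ref{l4.2}, the number of pairs $(f,g)$ with
$\tau_g(f)=g$ and $\cB_g=\cB$ is
\begin{equation}\label{eq4.2}
O(q^{be-Qh}\cdot q^{d-be+h})=O(q^{d-(Q-1)h}).
\end{equation}

(1) Take $r=Q-1$. The sum counts all pairs with $\tau_g(f)=g$. Those
with $g=0$ contribute $O(q^d)$. For the others $h=O(e)$. By
(\ref{eq4.2}) and Lemma \ref{l2.4}, each value of $h$ contributes
$O((h+1)^{Q-1}q^d)$.

(2) By (\ref{eq4.2}) and (\ref{eq2.1}), the solutions with
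$h(\cB_g)>H$ contribute $O(\eta(H)q^d)$. There remain the sheaves $\cB$
of rank $b<r$ with $h(\cB)\le H$. They form a finite set which does not
depend on $\cL$. Fix one of them. If $(f,g)$ is a solution with
$\cB_g=\cB$, then $g=\tau_g(f)$ is a section of $\cB\otimes\cM$.
Together with Lemma \ref{l4.2}(1) this gives
\[
g\in H^0((\cB\cap F^*\cB)\otimes\cM).
\]

Suppose that $\cB$ and $F^*\cB$ have the same generic fibre in $K^r$.
The reduced echelon basis of this subspace is then fixed by the $Q$-th
power map, so the subspace is defined over $\F_Q$. It is a proper
subspace, and hence the $g_i$ are dependent over $\F_Q$. This is a
contradiction.

Therefore $\cB\cap F^*\cB$ has rank at most $b-1$, and a coordinate
projection embeds it in $\cO^{b-1}$. So there are $O(q^{(b-1)e})$
choices for $g$. Each of them admits $O(q^{d-be+H})$ choices for $f$.
\end{proof}

For the rest of this section assume that $r\le Q-2$.

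\begin{defn}\label{d4.4}\rm
Let $U\subset O_P$ be a union of cosets of $t^{Qa}O_P$, where $a\ge0$.
For $g\in O_P^r$ and $n\ge1$ put
\[
w_{P,n}(g,U)=|P|^{rn}\,\mu\{f\in U:T(fg)\equiv g\bmod t^nO_P^r\}.
\]
Suppose that $B=B_P(g)$ has finite index. The map $f\mapsto T(fg)$
sends Haar measure on $O_P$ to Haar measure on $B$, and therefore
\begin{equation}\label{eq4.3}
w_{P,n}(g,U)\le[O_P^r:B+t^nO_P^r]\le i_P(g).
\end{equation}
The same map sends $t^{Qa}O_P$ onto $t^aB$. Hence, as soon as
$t^nO_P^r\subset t^aB$, the number $w_{P,n}(g,U)$ is equal to
\begin{equation}\label{eq4.4}
w_P(g,U):=i_P(g)\,|P|^{(r-Q)a}\,
\#\{f\in U/t^{Qa}O_P:T(fg)\equiv g\bmod t^aB\}.
\end{equation}
In particular $w_P(g,O_P)$ is $i_P(g)$ if $g\in B$, and is $0$
otherwise.
\end{defn}

\begin{lemma}\label{l4.5}
We have $i_P(g)<\infty$ for almost all $g\in O_P^r$. If $\Sigma$ is
admissible, then
\[
\int_{O_P^r}w_P(g,\Sigma_P)\,dg=\mu(\Sigma_P).
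\]
\end{lemma}

\begin{proof}
A submodule $B\subset O_P^r$ of index $q^h$ corresponds to a subsheaf
$\cB\subset\cO^r$ with $h(\cB)=h$ which equals $\cO^r$ away from $P$.
The module $F^*B$ has measure $q^{-Qh}$.

If $i_P(g)=\infty$, then $B_P(g)$ is contained in submodules $B$ of
arbitrarily large finite index. By Lemma \ref{l4.1}, $g\in F^*B$ for all
of them. By (\ref{eq2.1}) such $g$ form a null set. Lemma \ref{l4.1}
and (\ref{eq2.1}) also give
\[
\int i_P(g)\,dg\le\sum_B\,[O_P^r:B]^{1-Q}<\infty .
\]

For $f\in\Sigma_P$, the map $g\mapsto T(fg)-g$ is a surjective
continuous endomorphism of $O_P^r$ by Lemma \ref{l3.4}(1). So it
preserves Haar measure. By Fubini's theorem,
$\int w_{P,n}(g,\Sigma_P)\,dg=\mu(\Sigma_P)$ for every $n$. Now let
$n\to\infty$, using (\ref{eq4.3}) and dominated convergence.
\end{proof}

\begin{lemma}\label{l4.6}
Let $D=\sum a_PP$ be an effective divisor with $\deg D\le e/(2Q)$. For
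each $P$ let $U_P\subset O_P$ be a nonempty union of cosets of
$t^{Qa_P}O_P$. Let $g\in H^0(\cM)^r$, and assume that $\cB_g$ has rank
$r$. If $e$ exceeds a bound depending only on $X$ and $Q$, then
\[
\#\{f\in H^0(\cN):\tau_g(f)=g,\ f\in U_P\mbox{ for all }P\}
=\frac{|H^0(\cN)|}{|H^0(\cM)|^r}\prod_Pw_P(g,U_P).
\]
\end{lemma}

\begin{proof}
If $g\notin H^0(\cB_g\otimes\cM)$, both sides vanish. So assume that
$g\in H^0(\cB_g\otimes\cM)$.

Since $r\le Q-2$, Lemma \ref{l4.2}(2) gives
$\lambda(\cK_g(-D))\ge e/(2Q)-O(1)$. Thus
$H^1(\cK_g(-D))=H^1(\cK_g)=0$ for large $e$. By (\ref{eq4.1}), the
sections $f$ with $\tau_g(f)=g$ form a torsor under $H^0(\cK_g)$.

The sequence (\ref{eq4.1}) remains exact on $D$, and
$(F_*\cN)|_D=F_*(\cN/\cN(-QD))$. The sections of this sheaf which map to
$g|_D$ in $(\cB_g\otimes\cM)|_D$ form a torsor under $H^0(\cK_g|_D)$, a
group of order $q^{(Q-r)\deg D}$. Since
$H^0(\cK_g)\to H^0(\cK_g|_D)$ is surjective, each of them has the same
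number of global lifts. By (\ref{eq4.4}), the required number is
\[
|H^0(\cK_g)|\prod_P\frac{w_P(g,U_P)}{i_P(g)} .
\]

Finally $H^1(\cN)=0$, so $H^1(\cB_g\otimes\cM)=0$ by (\ref{eq4.1}).
Hence
\[
|H^0(\cK_g)|=\frac{|H^0(\cN)|}{|H^0(\cB_g\otimes\cM)|}
=\frac{|H^0(\cN)|}{|H^0(\cM)|^r}\prod_Pi_P(g). \qedhere
\]
\end{proof}

\begin{proof}[\indent Proof of Theorem \ref{t1.2}]
Fix integers $R>H\ge1$, and let $S$ be the set of places of degree at
most $R$. We take $R$ so large that $S$ is nonempty and contains the
exceptions to Definition \ref{d2.1}(ii). If $g$ is $H$-regular, then
$i_P(g)=1$ for all $P\notin S$. Recall also that $H^0(\cM)$ surjects
onto $H^0(\cM|_D)$ for every effective divisor $D$ of degree $<e$.

Step 1. We count the solutions $(f,g)$ with $f\in\cF_S$ and with $g$
$H$-regular. Let $Z$ be their number.

Define a function $\Psi$ on $\prod_{P\in S}O_P^r$ by
\[
\Psi(g)=\prod_{P\in S}w_P(g,\Sigma_P)\quad\mbox{if }
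\prod_{P\in S}i_P(g)\le q^H,
\]
and $\Psi(g)=0$ otherwise. Then $0\le\Psi\le q^H$. Changing $g$ by an
element of $t^{Qn}O_P^r$ changes $T(fg)$ by an element of $t^nO_P^r$.
If $i_P(g)\le q^H$ and $n>H$, this leaves $B_P(g)$ unchanged, by
Nakayama's lemma. It follows from (\ref{eq4.4}) that $\Psi$ factors
through a finite quotient which does not depend on $\cL$. So for large
$e$ the average of $\Psi$ over $H^0(\cM)^r$ is $\int\Psi$.

A system $(B_P)_{P\in S}$ of submodules of total index $q^h$
corresponds to a subsheaf $\cB\subset\cO^r$ with $h(\cB)=h$. By Lemma
\ref{l4.1}, the set where $B_P(g)=B_P$ for all $P\in S$ has measure at
most $q^{-Qh}$. On this set $\prod_{P\in S}w_P(g,\Sigma_P)\le q^h$.
Lemma \ref{l4.5} and (\ref{eq2.1}) therefore give
\[
\int\Psi=\prod_{P\in S}\mu(\Sigma_P)+O(\eta(H)).
\]

Apply Lemma \ref{l4.6} with $U_P=\Sigma_P$ for $P\in S$ and $U_P=O_P$
for $P\notin S$. For large $e$ we get
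\[
\frac{Z}{|H^0(\cN)|}=\frac{1}{|H^0(\cM)|^r}
\sum_{g\ H\mbox{\scriptsize-regular}}\Psi(g).
\]
Suppose that $\Psi(g)\ne0$ but $g$ is not $H$-regular. Then $\cB_g$ has
rank $r$ and $i_P(g)>1$ for some $P\notin S$, so $h(\cB_g)>R$. By Lemma
\ref{l4.2}(1) and (\ref{eq2.1}), the proportion of such $g$ in
$H^0(\cM)^r$ is $O(\eta(R))$. Hence
\begin{equation}\label{eq4.5}
\frac{Z}{|H^0(\cN)|}=\prod_{P\in S}\mu(\Sigma_P)
+O\big(\eta(H)+q^H\eta(R)\big).
\end{equation}

Step 2. Let $P$ be a place with $R<\deg P\le e/(2Q)$. We bound the
number of solutions in which $g$ is $H$-regular and $v_P(f)\ge2$.

Apply Lemma \ref{l4.6} with $D=P$ and $U_P=t^2O_P$. Since $i_P(g)=1$,
we have $w_P(g,U_P)=w_{P,1}(g,U_P)$. The product of the other local
factors is at most $q^H$. The function $w_{P,1}(g,U_P)$ depends only on
$g$ modulo $t^Q$, and $Q\deg P<e$. So its average over $H^0(\cM)^r$
equals its integral over $O_P^r$. By Fubini's theorem and Lemma
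\ref{l3.4}(2), this integral is at most $Q^r\mu(U_P)=Q^r|P|^{-2}$.

The number of solutions in question is therefore
$O(q^{d+H}|P|^{-2})$. Summing over $P$, we obtain $O(q^{d+H-R})$.

Step 3. Let $E$ be the set of nonzero $f\in H^0(\cN)$ with a multiple
zero at a place of degree $>e/(2Q)$. By Lemma \ref{l2.2}(1),
$|E|=O(q^{d-e/(2Q)})$. By H\"older's inequality and Lemma
\ref{l4.3}(1), the number of solutions with $f\in E$ is at most
\[
\sum_{f\in E}|V_f|^{Q-2}\le|E|^{\frac1{Q-1}}
\Big(\sum_f|V_f|^{Q-1}\Big)^{\frac{Q-2}{Q-1}}
=O\big(e^Qq^{\,d-e/(2Q(Q-1))}\big).
\]
This is $o(q^d)$ as $e\to\infty$.

Step 4. Let $Y$ be the number of solutions with $f\in\cF$. The
solutions counted by $Y$ and not by $Z$ are bounded in Lemma
\ref{l4.3}(2). By Lemma \ref{l2.2}(2), those counted by $Z$ and not by
$Y$ are bounded in Step 2 and Step 3. Together with (\ref{eq4.5}) this
gives
\[
\limsup_{e\to\infty}\Big|\frac{Y}{|H^0(\cN)|}
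-\prod_{P\in S}\mu(\Sigma_P)\Big|=O\big(\eta(H)+q^H\eta(R)\big).
\]
Let $R\to\infty$ and then $H\to\infty$. We find that
$Y/|H^0(\cN)|\to\delta$. By Lemma \ref{l2.2}(3), $Y/|\cF|\to1$. By
Lemma \ref{l3.3}, $Y/|\cF|$ is the average number of surjections
$A_f\to\F_Q^r$.
\end{proof}

\begin{remark}\rm
The argument stops at $r=Q-1$. There the series (\ref{eq2.1}) diverges,
and for an $H$-regular tuple $\cK_g$ is a line bundle of bounded degree,
so that the proof of Lemma \ref{l4.6} no longer applies.
\end{remark}

\section{Proof of Theorem \ref{t1.3}}

In this section $\qb{n}{i}$ denotes the number of $i$-dimensional
subspaces of $\F_Q^n$, and $G_i=|GL_i(\F_Q)|$. We use the following form
of the Bonferroni inequalities.

\begin{lemma}\label{l5.1}
For integers $j,m,\rho\ge0$ put
\[
U_m(\rho)=\sum_{i=0}^m(-1)^iQ^{i(i-1)/2}\qb{j+i}{j}\qb{\rho}{j+i}.
\]
Then $U_m(j)=1$, and $(-1)^mU_m(\rho)\ge0$ for $\rho\ne j$.
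\end{lemma}

\begin{proof}
The cases $\rho\le j$ are clear. Let $n=\rho-j\ge1$. Counting flags in
two ways gives $\qb{j+i}{j}\qb{\rho}{j+i}=\qb{\rho}{j}\qb{n}{i}$. The
recursion $\qb{n}{m}=\qb{n-1}{m-1}+Q^m\qb{n-1}{m}$ shows, by induction
on $m$, that
\[
\sum_{i=0}^m(-1)^iQ^{i(i-1)/2}\qb{n}{i}
=(-1)^mQ^{m(m+1)/2}\qb{n-1}{m}. \qedhere
\]
\end{proof}

\begin{proof}[\indent Proof of Theorem \ref{t1.3}]
Put $\rho(f)=\dim_{\F_Q}A_f$ and
$\varepsilon=\prod_{i=1}^{Q-2}(Q^i-1)^{-1}$. By Theorem \ref{t1.2}, the
average of $\qb{\rho(f)}{r}$ over $\cF$ tends to $1/G_r$ for
$0\le r\le Q-2$.

Case 1. $j\le Q-2$.

For $0\le m\le Q-2-j$, the average of $U_m(\rho(f))$ tends to
$u_m=\sum_{i=0}^m(-1)^ic_i$, where
\[
c_i=\frac{Q^{i(i-1)/2}}{G_{j+i}}\qb{j+i}{j}
=\frac{1}{G_j\,Q^{ij}\prod_{l=1}^i(Q^l-1)} .
\]
Put $u_{-1}=0$, and take $m=Q-2-j$. By Lemma \ref{l5.1}, the lower and
upper limits of $\pi_j(\cL)$ lie between $u_{m-1}$ and $u_m$.

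Euler's identity
\[
\sum_{i\ge0}\frac{(-z)^i}{\prod_{l=1}^i(Q^l-1)}=\prod_{l\ge1}(1-zQ^{-l})
\]
with $z=Q^{-j}$ gives $\sum_{i\ge0}(-1)^ic_i=\pi_j$. The $c_i$ decrease,
so $\pi_j$ also lies between $u_{m-1}$ and $u_m$. The error in (1) is
thus at most $c_m$. Moreover
\[
\frac{c_m}{\varepsilon}
=\prod_{l=1}^j\frac{Q^{m+l}-1}{Q^{m+l-1}(Q^l-1)}
\le\prod_{l=1}^j\frac{Q}{Q^l-1}\le\frac32 .
\]

If $j\le Q-3$, Lemma \ref{l5.1} with $m=1$ shows that the lower limit
of $\pi_j(\cL)$ is at least $u_1=c_0-c_1>0$. This proves (2).

Case 2. $j>Q-2$.

If $\rho(f)=j$, then $\qb{\rho(f)}{Q-2}\ge1$. Hence the upper limit of
$\pi_j(\cL)$ is at most $1/G_{Q-2}\le\varepsilon$. We also have
$0\le\pi_j\le1/G_j\le\varepsilon$. This proves (1) in the remaining
case.
\end{proof}

\end{document}
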